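# Quantitative nilpotency and continuity of Lyapunov exponents for analytic quasi-periodic cocycles at every frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sadel and Xu proved that an analytic cocycle with top Lyapunov exponent $-\infty$ is nilpotent. Over torus translations we strengthen this to a two-sided inequality: $e^{L_1}$ is Hölder-equivalent to the norm of one explicit iterate, with constants independent of the frequency. The same holds for every exponent. We also prove that the whole Lyapunov spectrum is jointly continuous at every ergodic translation, for any number of frequencies, any matrix size, and with singular cocycles allowed. The main tool is a multiscale estimate that needs no arithmetic condition.

## 1. Introduction

Let $\mathbb T^\ell=\mathbb R^\ell/\mathbb Z^\ell$ and $h>0$. Let $\mathcal A_h$ be the space of bounded holomorphic $d\times d$ matrix functions on
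$$\mathbb T^\ell_h=\{z\in\mathbb C^\ell/\mathbb Z^\ell:\ |\operatorname{Im}z_i|<h\text{ for all }i\}.$$
We write $\|A\|_h$ and $\|A\|_0$ for the supremum of the operator norm over $\mathbb T^\ell_h$ and over $\mathbb T^\ell$. For $\alpha\in\mathbb T^\ell$ put $Tx=x+\alpha$ and $A_n(x)=A(T^{n-1}x)\cdots A(x)$. With $\sigma_k$ the $k$-th singular value, the Lyapunov exponents and their partial sums are
$$L_k(\alpha,A)=\lim_n\frac1n\int_{\mathbb T^\ell}\log\sigma_k(A_n),\qquad S_k=L_1+\dots+L_k=\inf_n\frac1n\int_{\mathbb T^\ell}\log\|\Lambda^kA_n\|.$$
Set $S_0=0$ and $L_{d+1}=-\infty$. Call $\alpha$ *ergodic* if $\xi\cdot\alpha\notin\mathbb Z$ for all nonzero $\xi\in\mathbb Z^\ell$.

### Known results

The main theorem of Sadel and Xu [SX] states that $L_1=-\infty$ implies $A_{r+1}\equiv0$, where $r$ is the maximal rank of $A$. They allow general analytic base maps, with torus translations as their prime example. Duarte and Klein [DK] independently proved nilpotency for translations.

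These statements give no information when $L_1$ is finite but very negative. The difficulty is that ranks jump under perturbation. Continuity theorems, combined with compactness, give non-quantitative information. The best ones I know are the following.

| Source | Frequencies | Cocycles | Continuity |
|---|---|---|---|
| Avila–Jitomirskaya–Sadel [AJS] | $\ell=1$ | any $d$ | in $(\alpha,A)$, at irrational $\alpha$ |
| Bourgain [B], extended by Powell [P] | any $\ell$ | $d=2$, $\det A\not\equiv0$ | in $(\alpha,A)$ at ergodic $\alpha$; in $A$ for all $\alpha$ |
| Duarte–Klein [DK] | any $\ell$ | any $d$ | in $A$, for fixed Diophantine $\alpha$ |

### New results

**Theorem 1 (quantitative nilpotency).** *There is $C=C(\ell,h,d)$ with the following property. Let $\alpha\in\mathbb T^\ell$ be arbitrary, let $\|A\|_h\le1$, let $r$ be the maximal rank of $A$, and put $D=\min(d,r+1)$. For $1\le k\le D$ and $p=D+1-k$,*
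$$C\big(\log\|\Lambda^kA_p\|_0-1\big)\ \le\ L_k(\alpha,A)\ \le\ \frac1{kp}\log\|\Lambda^kA_p\|_0 .$$

For $k=1$ this reads
$$e^{DL_1}\le\|A_D\|_0\le e\cdot e^{L_1/C}.$$
The case $L_1=-\infty$ is the Sadel–Xu theorem for translations, with the same nilpotency index.

The index $p$ is optimal for each $k$, as the constant cocycle $I_{k-1}\oplus J_p\oplus0$ shows, where $J_p$ is a nilpotent Jordan block. The scalar cocycles $\exp\big(N(\cos2\pi x-\cosh2\pi h)\big)$ show that $C$ must depend on $h$.

**Theorem 2 (continuity).** *For all $\ell,d,k$, the function $L_k:\mathbb T^\ell\times\mathcal A_h\to[-\infty,\infty)$ is*

1. *jointly continuous at every $(\alpha,A)$ with $\alpha$ ergodic;*
2. *continuous in $A$ for every fixed $\alpha$.*

This contains the three continuity statements in the table. It is well known that ergodicity is needed in part 1. Indeed, $\operatorname{diag}(e^{\cos2\pi\xi\cdot x},e^{-\cos2\pi\xi\cdot x})$ has $L_1=2/\pi$ if $\xi\cdot\alpha\in\mathbb Z$, and $L_1=0$ otherwise.

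Theorem 1 is deduced from the following estimate.

**Theorem 3 (avalanche principle in the mean).** *There are $C,c>0$, depending only on $\ell$ and $h$, with the following property. Let $\alpha$ be arbitrary, $\|A\|_h\le1$ and $M\ge1$. Suppose that*
$$\int\log\|A_2\|\ge-M,\qquad\|\Lambda^2A\|_0\le e^{-\gamma},\qquad\gamma\ge CM .$$
*Then*
$$\Big|L_1(\alpha,A)-\int\log\frac{\|A_2\|}{\|A\|}\Big|\le CMe^{-c\gamma/M}.$$

Section 7 gives three applications:

- an extension of Theorem 1 to other bases, including compact homogeneous spaces and integrable twist maps;
- Hölder stability of the sum of the finite exponents at singular cocycles;
- large-coupling asymptotics for multi-frequency Schrödinger cocycles, uniform in the frequency.

I do not claim the quantitative inequality for every analytic base map allowed in [SX], for example hyperbolic ones.

### Method and credits

Comparing successive scales through an avalanche principle is an idea of Goldstein and Schlag [GS]. Combining Fourier decay of subharmonic functions with almost invariance under $T$ goes back to Bourgain and Goldstein [BG]. Lemma 2.1 is standard in substance (compare [B, DK]). Theorem 1 is analogous to Bochi's inequality for the joint spectral radius [Bo].

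The usual multiscale scheme needs $u_n=-\frac1n\log\|A_n\|$ to be close to its mean. For resonant $\alpha$ this fails over arbitrarily many scales. Here we truncate $u_n$ and obtain a doubling inequality whose main error is only $\|u_n\circ T^n-u_n\|_{L^2}$. We then show that these errors are summable along a random, nearly dyadic sequence of scales, uniformly in $\alpha$.

## 2. Three lemmas

In Sections 2–4, the constants $C,c>0$ depend only on $\ell$ and $h$, and may change from line to line. We write $|\xi|$ for the maximum norm and $\langle t\rangle=\operatorname{dist}(t,\mathbb Z)$.

**Lemma 2.1.** *Let $v\le0$ be plurisubharmonic on $\mathbb T^\ell_h$, with $\sup_{\mathbb T^\ell}v\ge-M$, where $M>0$. Then*
$$\int_{\mathbb T^\ell}e^{c|v|/M}\le C,\qquad\|v\|_{L^2}\le CM,\qquad\sum_{|\xi|\ge K}|\hat v(\xi)|^2\le\frac{CM^2}K\quad(K\ge1).$$

*Proof.* First let $w\le0$ be subharmonic on $\{|\operatorname{Im}\zeta|<h\}\subset\mathbb C$, with $w(0)\ge-1$. The Riesz decomposition gives $-w=\int G(\cdot,\zeta)\,d\nu(\zeta)+H$, where $G$ is the Green function of the strip and $H\ge0$ is harmonic. Let $\Pi=[-3,3]\times[-h/2,h/2]$. Evaluation at $0$ gives $\nu(\Pi)\le C$.

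The function $\int_{\Pi^c}G\,d\nu+H$ is nonnegative, harmonic inside $\Pi$, and at most $1$ at $0$. By Harnack's inequality and the smoothness of $G(s,\zeta)+\log|s-\zeta|$,
$$w(s)=\int_\Pi\log|s-\zeta|\,d\nu(\zeta)+R(s),\qquad|R|+|R'|\le C\text{ on }[-2,2].$$
It follows that
$$\int_0^1e^{c|w(s)|}ds\le C,\qquad\int_0^1|w(s+t)-w(s)|^2ds\le Ct\quad(0\le t\le1).\tag{1}$$
The first bound is Jensen's inequality, with $c\,\nu(\Pi)\le1/2$. The second follows from Minkowski's inequality, because $\big|\log|s+t-\zeta|-\log|s-\zeta|\big|$ does not decrease when $\zeta$ is replaced by $\operatorname{Re}\zeta$, and $\int_{\mathbb R}\log^2|1+t/s|\,ds=Ct$.

Let $x_0$ maximize $v$ on $\mathbb T^\ell$. Apply (1) to $v(x_0+\zeta y)/M$ for $y\in\partial[-\frac12,\frac12]^\ell$ and integrate in polar coordinates. This gives the first assertion, and hence the second.

Next apply (1) to $v(x+\zeta e_i)/(M+|v(x)|)$ and integrate over $x$. This gives $\|v(\cdot+te_i)-v\|_{L^2}^2\le CM^2t$. The average of $|e^{2\pi i\xi_it}-1|^2$ over $t\in[0,1/K]$ is at least $1$ when $|\xi_i|\ge K$. Parseval's identity gives the third assertion. ∎

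For a holomorphic matrix function $F$ of any size with $\|F\|_h\le1$, put
$$a(F)=-\int_{\mathbb T^\ell}\log\|F\|\in[0,\infty].$$
Lemma 2.1 gives
$$-\log\|F\|_0\ \le\ a(F)\ \le\ \big\|\log\|F\|\big\|_{L^2}\ \le\ -C\log\|F\|_0.\tag{2}$$
If $F,F'$ are two such functions with $\|F\|_0,\|F'\|_0\ge e^{-M}$ and $M\ge1$, then
$$|a(F)-a(F')|\le CM\|F-F'\|_0^{c/M}.\tag{3}$$
This follows from Lemma 2.1 and the inequality $|\log s-\log t|\le\theta^{-1}|s-t|^\theta(s^{-\theta}+t^{-\theta})$, with $\theta=c/M\le1$.

**Lemma 2.2.** *For square matrices with $\|P\|,\|R\|\le1$,*
$$\big|\,\|PQR\|\,\|Q\|-\|PQ\|\,\|QR\|\,\big|\le\|\Lambda^2Q\|.$$

*Proof.* For unit vectors $x,y,x',y'$,
$$(PQRx,y)(Qx',y')-(PQx',y)(QRx,y')=\big(\Lambda^2Q(Rx\wedge x'),\,P^*y\wedge y'\big).$$
The right side has modulus at most $\|\Lambda^2Q\|$. The suprema of the moduli of the two products on the left are $\|PQR\|\|Q\|$ and $\|PQ\|\|QR\|$. ∎

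We record a consequence. If $\|A\|_h\le1$, $q,s\ge1$ and $a:=a(A_{q+s})<\infty$, then
$$\|\Lambda^2A_q\|_0\le e^{-2a-1}\quad\Longrightarrow\quad a(A_{q+2s})\le C(1+a).\tag{4}$$
Indeed, some $x$ satisfies $\|A_{q+s}(x)\|\,\|A_{q+s}(T^sx)\|\ge e^{-2a}$. Apply Lemma 2.2 to $R=A_s(x)$, $Q=A_q(T^sx)$ and $P=A_s(T^{q+s}x)$. This gives $\|A_{q+2s}\|_0\ge e^{-2a-1}$, and (2) gives (4).

The last lemma contains all the arithmetic in the paper. Let $\psi(t)=\min(t,1/t)$, with $\psi(0)=0$. For $K\in\{1,2,4,\dots\}$ put
$$W_{j,K}(\alpha)=\min\Big\{K^{-1/2},\sum_{K\le|\xi|<2K}\psi\big(2^j\langle\xi\cdot\alpha\rangle\big)\Big\},\qquad W(\alpha,j_0)=\sum_{j\ge j_0}\sum_KW_{j,K}(\alpha).$$

**Lemma 2.3.** *We have $W(\alpha,0)\le C$ for every $\alpha$. If $\alpha$ is ergodic and $\varepsilon>0$, there are $j_0$ and a neighbourhood of $\alpha$ on which $W(\cdot,j_0)\le\varepsilon$.*

*Proof.* Fix $K$ and write $\theta_\xi=\langle\xi\cdot\alpha\rangle$ for $|\xi|<2K$. By Cramer's rule, any $\ell+1$ such vectors $\xi_i$ satisfy a nontrivial integer relation $\sum q_i\xi_i=0$ with $|q_i|\le q:=\ell!(2K)^\ell$. Put $H=2\ell q$.

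We claim that there are no $\ell+1$ values $\theta_{\xi_i}\in(0,1/H]$ that differ pairwise by factors of at least $H$. Suppose there were, and choose $i$ with $\theta_{\xi_i}$ largest subject to $q_i\ne0$. Since $|q_i|\theta_{\xi_i}\le1/2$,
$$\theta_{\xi_i}\le\langle q_i\xi_i\cdot\alpha\rangle\le\sum_{m\ne i}|q_m|\theta_{\xi_m}\le\tfrac12\theta_{\xi_i},$$
which is a contradiction.

Taking a maximal separated family, we see that the numbers $\log_2\theta_\xi$ with $\theta_\xi>0$ lie in at most $\ell+1$ intervals of length $2\log_2H$. So at most $C\log(2K)$ integers $j$ satisfy $2^j\theta_\xi\in[K^{-\ell-1},K^{\ell+1}]$ for some $\xi$. For each $\xi$, the sum of $\psi(2^j\theta_\xi)$ over all other $j$ is at most $4K^{-\ell-1}$. There are at most $(4K)^\ell$ vectors $\xi$, so
$$\sum_jW_{j,K}(\alpha)\le CK^{-1/2}\log(2K).$$
This is summable over dyadic $K$, uniformly in $\alpha$, which proves the first assertion.

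By the same uniform bound, only finitely many $\xi\neq 0$ matter for the second assertion. For these, $\langle\xi\cdot\alpha'\rangle$ is bounded below when $\alpha'$ is near $\alpha$. Their contribution is therefore $O(2^{-j_0})$. ∎

## 3. The multiscale estimate

For a cocycle with $\|A\|_0\le1$, define on $\mathbb T^\ell$
$$g_n=-\log\|A_n\|\ge0,\qquad u_n=\frac{g_n}n,\qquad a_n=\int g_n,\qquad b_n=\frac{a_n}n.$$
The sequence $a_n$ is nondecreasing and superadditive. Hence $-L_1=\lim b_n=\sup b_n$. Let $I_j=\mathbb Z\cap[2^j,2^{j+1})$.

**Proposition 3.1.** *Let $M,\beta\ge1$ and $1\le j_0<J\le\infty$. Suppose that*
$$\|A\|_0\le1,\quad\|A\|_h\le e^M,\quad\|\Lambda^2A\|_0\le e^{-15\beta},\quad b_n\le M\text{ for }n<2^{J+1}.$$
*Put $\tilde b_n=\int\min(u_n,\beta)$ and $\tau=\sup_{n<2^{J+1}}|\{u_n>\beta\}|^{1/2}$. Then there are integers $n_j\in I_j$ such that, for all integers $j$ with $j_0<j\le J$,*
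$$\tilde b_{n_j}\le\tfrac12b_{n_{j-1}}+b_{n_{j_0+1}}-\tfrac12b_{n_{j_0}}+CM\big(\tau W(\alpha,j_0)+2^{-j_0}\big),\tag{5}$$
$$\|u_{n_j}\circ T-u_{n_j}\|_{L^1}\le CM2^{-j_0}.\tag{6}$$

*Proof.* All lengths used below are less than $2^{J+1}$, so the corresponding $g_n$ are finite almost everywhere. Put $\omega_n=\|u_n\circ T^n-u_n\|_{L^2}$.

**Step 1: a doubling inequality.** Let $n\ge2$ and $m=\lfloor n/2\rfloor\ge n/3$. We claim that
$$\tilde b_{2n}\le\tilde b_n+\tfrac12(b_{2m}-b_m)+\tau\omega_n+\tfrac1n.\tag{7}$$

Write $A_{2n}(x)=PQRV$, where the consecutive blocks have lengths $n-m,\ m,\ m,\ n-m$. Thus $RV=A_n(x)$ and $PQ=A_n(T^nx)$. Both $\|\Lambda^2Q\|$ and $\|\Lambda^2R\|$ are at most $e^{-5\beta n}$. Lemma 2.2, applied to $(P,Q,RV)$ and to $(Q,R,V)$, gives
$$\|PQRV\|\,\|Q\|\,\|R\|\ge\|PQ\|\,\|QR\|\,\|RV\|-2e^{-5\beta n}.$$
Put
$$y=g_n+g_n\circ T^n,\qquad\chi=\log\frac{\|Q\|\|R\|}{\|QR\|}\ge0.$$
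Since $\|Q\|\|R\|\ge e^{-y}$, we get
$$e^{-g_{2n}}\ge e^{-y-\chi}\big(1-2e^{2y+\chi-5\beta n}\big).$$
If $y+\chi\le2\beta n$, the last factor is at least $1-2e^{-2}>1/2$, so $g_{2n}\le y+\chi+1$. With $\Phi(t)=\min(t,\beta)$, it follows that
$$\Phi(u_{2n})\le\Phi\Big(\frac{y+\chi}{2n}\Big)+\frac1n\le\Phi\Big(\frac{u_n+u_n\circ T^n}2\Big)+\frac\chi{2n}+\frac1n .$$
This also holds when $y+\chi>2\beta n$, because $\Phi\le\beta$.

We now integrate. We have $\int\chi=2m(b_{2m}-b_m)\le n(b_{2m}-b_m)$. Also,
$$\Phi\Big(\frac{s+t}2\Big)\le\frac{\Phi(s)+\Phi(t)}2+\frac{|s-t|}2\,\mathbf 1_{\{\max(s,t)>\beta\}}.$$
The Cauchy–Schwarz inequality gives (7).

**Step 2: the errors are small on average over $n$.** For $n\geq 2$ put $\rho_n=(a_n-a_{n-1}+M)/n$. Let $\mathbb E_j$ denote the average over $n\in I_j$, where $1\le j\le J$. Telescoping gives
$$\mathbb E_j\rho_n\le3M2^{-j}.\tag{8}$$
Since $g_n\ge g_{n-1}$ and $g_n\ge g_{n-1}\circ T$,
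$$\|u_n-u_{n-1}\|_{L^1}\le\rho_n,\qquad\|u_n\circ T-u_n\|_{L^1}\le2\rho_n.\tag{9}$$

Write $\theta_\xi=\langle\xi\cdot\alpha\rangle$. We have $|\hat u_n(\xi)|\le b_n\le M$, and (9) gives $4\theta_\xi|\hat u_n(\xi)|\le2\rho_n$. Therefore
$$|\hat u_n(\xi)|\,|e^{2\pi in\xi\cdot\alpha}-1|\le\min\big(2\pi Mn\theta_\xi,\ \rho_n/\theta_\xi\big).$$
By (8), the $\mathbb E_j$-average of the left side is at most $CM\psi(2^j\theta_\xi)$.

Now apply Lemma 2.1 to $\frac1n\log\|A_n\|-M$. It shows that the part of $u_n\circ T^n-u_n$ with frequencies $K\le|\xi|<2K$ has $L^2$ norm at most $CMK^{-1/2}$. Using the better of the two bounds for each $K$, we obtain
$$\mathbb E_j\omega_n\le CM\sum_KW_{j,K}(\alpha).\tag{10}$$

**Step 3: choice of scales.** Take $t$ uniformly distributed in $[1,2)$ and put $n_j=\lfloor2^jt\rfloor$. Then $n_j$ is uniformly distributed in $I_j$, and $n_{j+1}\in\{2n_j,2n_j+1\}$. By (8), (10) and Markov's inequality, some $t$ satisfies both
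$$\sum_{j=j_0}^J\rho_{n_j}\le CM2^{-j_0},\qquad\sum_{j=j_0}^J\omega_{n_j}\le CM\,W(\alpha,j_0).$$
Fix such a $t$. Then (6) follows from (9).

For $j_0<i<J$, apply (7) with $n=n_i$, so that $m=n_{i-1}$. Use (9) to replace $2n$ by $n_{i+1}$ and $2m$ by $n_i$. Since $1/n\le\rho_n$, this gives
$$\tilde b_{n_{i+1}}\le\tilde b_{n_i}+\tfrac12(b_{n_i}-b_{n_{i-1}})+\tau\omega_{n_i}+2\rho_{n_i}+\rho_{n_{i+1}}.$$
Summing over $j_0<i<j$ and using $\tilde b_n\le b_n$ proves (5). ∎

## 4. Proof of Theorem 3

Throughout, $\|A\|_h\le1$ and $\|\Lambda^2A\|_0\le e^{-\gamma}$ with $\gamma\ge15$. Put $\beta=\gamma/15$ and $b_*=a_2-a_1\ge a_1$. We must compare $-L_1$ with $b_*$.

**Step 1: a conditional estimate.** Suppose that $1\le J<\infty$, $M'\ge1$, and $b_n\le M'$ for $n<2^{J+1}$. We claim that
$$b_n\le b_*+CM'e^{-c\gamma/M'}\quad\text{for some }n\in I_J.\tag{11}$$

Define $\tau$ as in Proposition 3.1. By Lemma 2.1, we can take $\varepsilon=e^{-c\gamma/M'}$ with $c$ small enough that $\tau+e^{-\beta}\le C\varepsilon^3$.

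For $n\ge2$ with $n+1<2^{J+1}$, let
$$w=g_{n+1}+g_{n-1}\circ T-g_n-g_n\circ T.$$
On the set where $u_n\le\beta$ and $u_n\circ T\le\beta$, Lemma 2.2 with $Q=A_{n-1}\circ T$ gives
$$|e^{-w}-1|\le e^{2\beta n-15\beta(n-1)}\le e^{-\beta}.$$
So $|w|\le2e^{-\beta}$ there. The complement has measure at most $2\tau^2$, and $\|w\|_{L^2}\le CM'n$ by (2). Hence $|a_{n+1}-2a_n+a_{n-1}|\le CM'n\varepsilon^3$. Summing twice gives
$$\Big|b_n-b_*+\frac{b_*-a_1}n\Big|\le CM'n^2\varepsilon^3\qquad(n<2^{J+1}).\tag{12}$$

Choose $j_0\ge1$ with $1/\varepsilon<2^{j_0}\le2/\varepsilon$. If $J\le j_0+1$, then (12) already gives (11). Otherwise, since $0\le b_*-a_1\le2M'$, it gives
$$|b_n-b_*|\le CM'\varepsilon\qquad(n\in I_{j_0}\cup I_{j_0+1}).\tag{13}$$
Also $b_n-\tilde b_n\le\tau\|u_n\|_{L^2}\le CM'\varepsilon$ for all $n<2^{J+1}$. Proposition 3.1 and Lemma 2.3 now yield
$$b_{n_j}-b_*\le\tfrac12(b_{n_{j-1}}-b_*)+CM'\varepsilon\qquad(j_0<j\le J).$$
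Iterating this from (13) proves (11).

**Step 2: removing the condition.** Assume $a_2\le M$ and that $\gamma/M$ is sufficiently large. Then $b_1,b_2,b_*\le M$. We claim that $b_n\le8M$ for all $n$.

Suppose not, and let $N\ge3$ be the first failure. By (4) with $s=\lfloor n/2\rfloor$ and $q=n-s$,
$$n\ge2,\quad\gamma\ge4b_n+1\quad\Longrightarrow\quad b_{\lfloor3n/2\rfloor}\le C(1+b_n).$$
Apply this seven times, starting from $n=N-1$. This is allowed when $\gamma/M$ is large. Since $\lfloor3n/2\rfloor\ge4n/3$, we reach an index $n'\in[4N,18N]$ with $b_{n'}\le CM$. By monotonicity of $a_n$ and minimality of $N$, there is $C_1=C_1(\ell,h)$ such that $b_n\le M':=C_1M$ for all $n\le4N$.

Choose $J$ with $N\le2^J<2N$. By (11), some $n\in[N,4N)$ satisfies
$$b_n\le M+CC_1Me^{-c\gamma/(C_1M)}\le2M.$$
Then $a_N\le a_n\le8MN$, contrary to the choice of $N$. This proves the claim.

Step 1 therefore applies for every $J$, with $M'=8M$. Letting $J\to\infty$ in (11) gives $-L_1\le b_*+CM\varepsilon$. By (13), $-L_1\ge b_{2^{j_0}}\ge b_*-CM\varepsilon$. ∎

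## 5. Proof of Theorem 1

Constants may now also depend on $d$. All exponents are nonpositive, so $S_k\le L_k\le S_k/k$. The upper bound follows from $S_k\le\frac1p\log\|\Lambda^kA_p\|_0$.

For the lower bound put $t_k=a(\Lambda^kA_{D+1-k})$. By (2), it suffices to prove
$$-S_k\le C(1+t_k).\tag{14}$$
We use downward induction on $k$. For $k=D$ we have $-S_D=t_D$, because $\Lambda^DA$ is either the scalar $\det A$ or identically zero.

Let $k<D$. We may assume $t_k<\infty$. Put
$$n=D-k,\qquad B=\Lambda^kA,\qquad M=1+t_k=1+a(B_{n+1}).$$
Let $\Gamma=\Gamma(\ell,h,d)$ be a large constant.

*Case 1: $t_{k+1}\le\Gamma M$.* By induction, $-S_k\le-S_{k+1}\le C(1+\Gamma M)$.

*Case 2: $t_{k+1}>\Gamma M$.* The singular value decomposition gives
$$\|\Lambda^2B_n\|=\|\Lambda^{k-1}A_n\|\,\|\Lambda^{k+1}A_n\|\le\|\Lambda^{k+1}A_n\|.$$
Since $t_{k+1}=a(\Lambda^{k+1}A_n)$, (2) implies $\|\Lambda^2B_q\|_0\le e^{-c\Gamma M}$ for all $q\ge n$.

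If $\Gamma$ is large, we may apply (4) to $B$ with $s=1$ and $q=n,\dots,2n-2$ in turn. (No application is needed if $n=1$.) This gives $a(B_{2n})\le C_2M$, with $C_2\ge1$ independent of $\Gamma$. After enlarging $\Gamma$, Theorem 3 applies to the cocycle $(n\alpha,B_n)$, with $C_2M$ in place of $M$. It gives
$$-nS_k=-L_1(n\alpha,B_n)\le a(B_{2n})+CC_2M\le C'M.$$

In both cases (14) holds. ∎

## 6. Proof of Theorem 2

Each $S_k$ is jointly upper semicontinuous, being an infimum of upper semicontinuous functions. It suffices to prove lower semicontinuity of $S_k$ at points where it is finite. Indeed, $L_k=S_k-S_{k-1}$ near such points, and $L_k\le S_k/k$ handles the points where $S_k=-\infty$. Multiplying by a scalar, we assume $\|A\|_h<1$.

### Part 1, for a simple top exponent

Let $\alpha$ be ergodic and $L:=L_1(\alpha,A)>L_2(\alpha,A)$. For nearby $(\alpha',A')$, iterates of $A'$ are taken with frequency $\alpha'$.

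Since $A_d\not\equiv0$, Theorem 1 gives $M_0\ge1$ such that $L_1(\alpha',A')\ge-M_0$ near $(\alpha,A)$. Fix
$$0<\kappa<\min(1,L-L_2(\alpha,A)),\qquad0<\delta<\kappa/120.$$

We need the standard fact that $\limsup_q\frac1q\log\|A_q\|_0\le L$. To see it, cut $A_q$ into blocks of length $m$ and average over the $m$ possible offsets. For every $t>0$ this gives
$$\log\|A_q\|\le\frac1m\sum_{i=0}^{q-m}\max(\log\|A_m\|,-t)\circ T^i.$$
Birkhoff averages of continuous functions converge uniformly. Letting $q$, then $t$, then $m$ tend to infinity proves the fact.

The same fact applies to $\Lambda^2A$. So we can fix $q\ge15/\kappa$ such that, on a neighbourhood of $(\alpha,A)$,
$$\|A'_q\|_0\le e^{q(L+\delta)},\qquad\|\Lambda^2A'_q\|_0\le e^{q(2L-\kappa)}.$$

Consider the cocycle $B=e^{-q(L+\delta)}A'_q$ with frequency $q\alpha'$. From now on $u_n$ and $b_n$ refer to $B$. We have
$$\sup_nb_n=\lim_n b_n=q\big(L+\delta-L_1(\alpha',A')\big).\tag{15}$$
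Hence Proposition 3.1 applies to $B$ with
$$J=\infty,\qquad M=q(M_0+1),\qquad\beta=q\kappa/15>8q\delta.$$
These parameters do not depend on $(\alpha',A')$. By Lemma 2.1 and (6), for $j>j_0$ and any $K\ge1$,
$$\|u_{n_j}-b_{n_j}\|_{L^2}\le CMK^{-1/2}+CM2^{-j_0}\sum_{0<|\xi|<K}\langle\xi\cdot q\alpha'\rangle^{-1}.\tag{16}$$

The frequency $q\alpha$ is ergodic. Choose $K$ large, and then choose $j_0$ large and the neighbourhood small, so that the right side of (16) is at most $q\delta$. By Lemma 2.3 and $\tau\le1$, we can also make the last term of (5) at most $q\delta$.

At $(\alpha',A')=(\alpha,A)$, (15) gives $b_n\le q\delta$ for all $n$. By (3), we can shrink the neighbourhood so that $b_n\le2q\delta$ for the finitely many $n<2^{j_0+2}$.

Now (5) and (16) give, for all $j>j_0$,
$$\min(b_{n_j},\beta)\le\tilde b_{n_j}+q\delta\le\tfrac12b_{n_{j-1}}+4q\delta.$$
Since $8q\delta<\beta$, induction yields $b_{n_j}\le8q\delta$ for all $j\ge j_0$. By (15), $L_1(\alpha',A')\ge L-7\delta$ throughout the neighbourhood. As $\delta$ is arbitrarily small, $L_1$ is continuous at $(\alpha,A)$.

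### Part 1, in general

Applying the above to $\Lambda^kA$ shows that $S_k$ is continuous at $(\alpha,A)$ whenever $L_k>L_{k+1}$.

For any $k$ with $L_k>-\infty$, let $\{k_1+1,\dots,k_2\}$ be the set of indices $i$ with $L_i=L_k$. Then $S_{k_1}$ and $S_{k_2}$ are continuous at $(\alpha,A)$. Since the exponents are nonincreasing, every cocycle satisfies
$$S_k\ge\frac{k_2-k}{k_2-k_1}S_{k_1}+\frac{k-k_1}{k_2-k_1}S_{k_2},$$
and equality holds at $(\alpha,A)$. So $S_k$ is lower semicontinuous there.

### Part 2

Replacing $(\alpha,A)$ by a suitable iterate, we may assume that the closure of $\mathbb Z\alpha$ is connected. Then $\alpha=\iota(\alpha_0)$ for a continuous homomorphism $\iota:\mathbb T^m\to\mathbb T^\ell$ and an ergodic $\alpha_0\in\mathbb T^m$. (If $\alpha=0$, take $m=1$ and $\iota=0$.)

The functions $A^x(y)=A(x+\iota y)$ are holomorphic on a tube whose width depends only on $h$ and $\iota$. Monotone convergence along $n=2^j$ gives
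$$S_k(\alpha,A)=\int_{\mathbb T^\ell}S_k(\alpha_0,A^x)\,dx.$$

Let $S_k(\alpha,A)>-\infty$ and $A'\to A$. By part 1, $S_k(\alpha_0,A'^x)\to S_k(\alpha_0,A^x)$ for every $x$. By (14) and (2),
$$0\le-S_k(\alpha_0,A'^x)\le C\big(1-\log\|\Lambda^kA'_d(x)\|\big).$$
Since $\Lambda^kA_d\not\equiv0$, (2) shows that the right side stays bounded in $L^2(dx)$. The integrands are therefore uniformly integrable, and $S_k(\alpha,A')\to S_k(\alpha,A)$. ∎

## 7. Applications

### Other base dynamics

Let $\mathbb T^\ell$ act analytically on a compact analytic manifold $X$, preserving a probability measure $\mu$. Let $f(x)=\alpha(x)\cdot x$, where $\alpha:X\to\mathbb T^\ell$ is measurable and constant on orbits. Then $f$ preserves $\mu$. Examples are translations of compact connected Lie groups and of their homogeneous spaces, and twist maps $(x,y)\mapsto(x,y+\alpha(x))$.

**Corollary 4.** *Fix a complex neighbourhood $\Omega$ of $X$. There is $C$, depending only on the action, $\Omega$ and $d$, such that every holomorphic $A$ with $\sup_\Omega\|A\|\le1$ and maximal rank $r$ satisfies*
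$$C\Big(\int\log\|A_D\|\,d\mu-1\Big)\le L_1(f,A)\le\frac1D\int\log\|A_D\|\,d\mu,\qquad D=\min(d,r+1).$$

*Proof.* The upper bound is subadditivity. By compactness, all the maps $y\mapsto y\cdot x$ extend holomorphically to maps $\mathbb T^\ell_h\to\Omega$, for a single $h>0$. Apply Theorem 1 to $y\mapsto A(y\cdot x)$ with frequency $\alpha(x)$. For every $n$ this gives
$$\frac1n\int\log\|A_n(y\cdot x)\|\,dy\ge C\big(\log\|A_D(x)\|-1\big).$$
Integrate with respect to $\mu$ and let $n\to\infty$. ∎

### Stability at singular cocycles

Sadel and Xu also study cocycles for which only some exponents are $-\infty$. At such cocycles the sum of the finite exponents is Hölder stable, even when $\alpha$ is rational or Liouville.

**Corollary 5.** *Let $\alpha$ be arbitrary, and suppose $L_k(\alpha,A)>-\infty=L_{k+1}(\alpha,A)$. There are $C,c>0$, depending on $(\alpha,A)$, such that*
$$|S_k(\alpha',A')-S_k(\alpha,A)|\le C\eta^c$$
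*whenever $\eta=\operatorname{dist}(\alpha',\alpha)+\|A'-A\|_h$ is small enough.*

*Proof.* Assume $\|A\|_h<1$. Put $B=\Lambda^kA_d$ and $B'=\Lambda^kA'_d$, with frequencies $d\alpha$ and $d\alpha'$. Theorem 1 gives $\Lambda^{k+1}A_d\equiv0$, so $\Lambda^2B\equiv0$. Also $B_2\not\equiv0$, since $S_k>-\infty$.

The quantities $\|B'-B\|_0$, $\|B'_2-B_2\|_0$ and $\|\Lambda^2B'\|_0$ are all $O(\eta)$. By (2), $a(B'_2)$ stays bounded. Theorem 3 gives
$$d\,S_k(\alpha',A')=a(B')-a(B'_2)+O(\eta^c).$$
Letting $\gamma\to\infty$ in Theorem 3 gives $d\,S_k(\alpha,A)=a(B)-a(B_2)$. Now apply (3). ∎

### Large coupling

**Corollary 6.** *Let $v$ be a nonconstant bounded holomorphic function on $\mathbb T^\ell_h$. There are $C,c>0$, depending only on $v$, $\ell$ and $h$, such that for all $\alpha\in\mathbb T^\ell$, $E\in\mathbb C$ and $|\lambda|\ge C$,*
$$\left|L_1\left(\alpha,\begin{pmatrix}E-\lambda v&-1\\1&0\end{pmatrix}\right)-\int\log|E-\lambda v|\right|\le C|\lambda|^{-c}.$$
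*In particular, $L_1\ge\log|\lambda|-C$.*

Han and Marx [HM] proved such a formula for $\ell=1$, with an explicit exponent, and noted that their argument does not extend to $\ell>1$. For $\ell>1$, Duarte and Klein [DK] obtained the weaker error $e^{-c(\log|\lambda|)^b}$, for Diophantine $\alpha$ only. Bourgain [B] proved a lower bound $c\log|\lambda|$ for all $\alpha$.

*Proof.* Let $s=1+\|E-\lambda v\|_h$, and let $B$ be the displayed matrix divided by $s$. Put $\phi=(E-\lambda v)/s$ and $B^0=\operatorname{diag}(\phi,0)$. Then
$$\|B\|_h\le1,\qquad\|\Lambda^2B\|_0=s^{-2},\qquad\|B-B^0\|_h=s^{-1}.$$

Since $v$ is nonconstant, $\|E-\lambda v\|_0$, $\|E-\lambda v\|_h$ and $|E|+|\lambda|$ are equivalent norms on the pairs $(E,\lambda)\in\mathbb C^2$. Hence $s\ge c|\lambda|$, and $a(\phi)\le C$ by (2).

For every $\alpha$ we have $a(B^0)=a(\phi)$ and $a(B^0_2)=2a(\phi)$. By (2) and (3), for large $s$,
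$$a(B)=a(\phi)+O(s^{-c}),\qquad a(B_2)=2a(\phi)+O(s^{-c}).$$
Theorem 3 with $\gamma=2\log s$ gives $L_1(\alpha,B)=-a(\phi)+O(s^{-c})$. Adding $\log s$ proves both assertions. ∎

## References

[AJS] A. Avila, S. Jitomirskaya, C. Sadel, *Complex one-frequency cocycles*, J. Eur. Math. Soc. 16 (2014), 1915–1935.

[Bo] J. Bochi, *Inequalities for numerical invariants of sets of matrices*, Linear Algebra Appl. 368 (2003), 71–81.

[B] J. Bourgain, *Positivity and continuity of the Lyapounov exponent for shifts on $\mathbb T^d$ with arbitrary frequency vector and real analytic potential*, J. Anal. Math. 96 (2005), 313–355.

[BG] J. Bourgain, M. Goldstein, *On nonperturbative localization with quasi-periodic potential*, Ann. of Math. 152 (2000), 835–879.

[DK] P. Duarte, S. Klein, *Continuity, positivity and simplicity of the Lyapunov exponents for quasi-periodic cocycles*, arXiv:1603.06851.

[GS] M. Goldstein, W. Schlag, *Hölder continuity of the integrated density of states for quasi-periodic Schrödinger equations and averages of shifts of subharmonic functions*, Ann. of Math. 154 (2001), 155–203.

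[HM] R. Han, C. A. Marx, *Large coupling asymptotics for the Lyapunov exponent of quasi-periodic Schrödinger operators with analytic potentials*, arXiv:1612.04321.

[P] M. Powell, *Continuity of the Lyapunov exponent for analytic multi-frequency quasiperiodic cocycles*, arXiv:2210.09285.

[SX] C. Sadel, D. Xu, *Singular analytic linear cocycles with negative infinite Lyapunov exponents*, arXiv:1601.06118.
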